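\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar{\partial}}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\can}{\mathrm{can}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[Collapsing of the pluriclosed flow]{Collapsing of the pluriclosed flow on K\"ahler minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the normalized pluriclosed flow on a compact K\"ahler manifold with semiample canonical bundle and positive Kodaira dimension. For every pluriclosed initial metric, we prove convergence to the twisted K\"ahler--Einstein metric of the canonical model, in $L^1$ and in the Gromov--Hausdorff topology. The convergence is smooth away from the singular fibers if the general fiber is a point or a torus. This confirms the limiting behavior conjectured by Streets for minimal K\"ahler surfaces of Kodaira dimension one and two.
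\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a compact complex manifold of dimension $n\geq2$. A Hermitian metric $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ is called {\it pluriclosed} if $\p\bp\omega=0$. Streets--Tian \cite{StT10} extended the K\"ahler--Ricci flow to such metrics. With $\tau_i:=g^{k\bar l}(\p_kg_{i\bar l}-\p_ig_{k\bar l})$, the normalized form of their {\it pluriclosed flow} is
\begin{equation}\label{PCF}
\p_tg_{i\bar j}=\p_{\bar j}\tau_i+\p_i\overline{\tau_j}+\p_i\p_{\bar j}\log\det g-g_{i\bar j}.
\end{equation}
For non-K\"ahler initial data this is a parabolic system, even when $X$ carries K\"ahler metrics. Nevertheless, Streets \cite[Section 6]{Str20} conjectured that on K\"ahler surfaces it has the same limits as the K\"ahler--Ricci flow. In particular, it should contract the $(-2)$-curves of a minimal surface of general type, and collapse a minimal properly elliptic surface to its base.

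Convergence for arbitrary initial data was proved on tori and compact ball quotients in \cite{Str16}. Bismut-flat backgrounds were treated in \cite{GJS23}, and long time existence on certain fibrations in \cite{FSV26}. Very recently, Streets \cite{Str26} proved the maximal existence conjecture of \cite{StT13} on all K\"ahler manifolds, and showed that \eqref{PCF} converges to the K\"ahler--Einstein metric when $K_X$ is ample.

This paper deals with the case where the limit is singular or of lower dimension. Assume that $X$ is K\"ahler, that $K_X$ is semiample, and that the Kodaira dimension $\kappa$ is positive. Let $f\colon X\to Y\subset\PP^N$ be the map to the canonical model; it has connected fibers and $\dim Y=\kappa$. We write $Y^\circ$ for the set of smooth points of $Y$ which are regular values of $f$, and $X^\circ:=f^{-1}(Y^\circ)$. Song--Tian \cite{ST07,ST12} constructed a canonical K\"ahler metric on $Y^\circ$ with
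\[
\mathrm{Ric}(\omega_{\can})=-\omega_{\can}+\omega_{\rm WP},
\]
where $\omega_{\rm WP}$ is the Weil--Petersson form of $f$. The K\"ahler--Ricci flow converges to it weakly \cite{Tsu88,TZ06,ST07,ST12} and locally uniformly on $X^\circ$ \cite{TWY18}. Gromov--Hausdorff convergence was established in general by Lee--Tosatti--Zhang \cite{LTZ26}. Our main result is as follows.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold with $K_X$ semiample and $\kappa>0$, and let $\omega_t$ solve \eqref{PCF} with an arbitrary pluriclosed initial metric. Then the following hold as $t\to\infty$.
\begin{enumerate}
\item $\omega_t\to f^*\omega_{\can}$ in $L^1(X)$, hence as currents. Moreover, $\omega_t\geq(1-o(1))f^*\omega_{\can}$ uniformly on compact subsets of $X^\circ$.
\item $(X,\omega_t)$ converges in the Gromov--Hausdorff topology to the metric completion of $(Y^\circ,\omega_{\can})$.
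\item If $\kappa=n$, or if the fibers over $Y^\circ$ are complex tori, then $\omega_t\to f^*\omega_{\can}$ in $C^\infty_{\rm loc}(X^\circ)$ with locally uniformly bounded curvature. In the second case, the restriction of $e^t\omega_t$ to each of these fibers converges smoothly to a flat metric.
\end{enumerate}
\end{thm}

Our starting point is Takahashi's treatment of the line bundle mean curvature flow \cite{Tak21}, which builds on \cite{FLSW14,Tsu88}. That flow is not a Monge--Amp\`ere flow, and yet the bounded solution of a degenerate complex Monge--Amp\`ere equation, perturbed by a small logarithmic pole, is a barrier for it. For \eqref{PCF}, the metric is described by a function $\phi$ together with a $(1,0)$-form $\eta$ \cite{Str16}, and we have no a priori pointwise bound on $\bp\eta$. The barrier still bounds $\phi$ from below, but the argument from above breaks down. We replace it by a monotonicity formula (Lemma \ref{mono}) and by a mean value inequality whose error is doubly logarithmic in the size of the metric (Lemma \ref{disc}). For (2), we use the heat equation along the flow to produce almost $1$-Lipschitz functions on all of $X$ from Lipschitz functions on $Y^\circ$.

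In dimension two the hypothesis of (3) always holds, and we obtain the conjectured picture.

\begin{cor}\label{surf}
Let $X$ be a minimal K\"ahler surface with $\kappa>0$, and let $\omega_t$ solve \eqref{PCF} with an arbitrary pluriclosed initial metric. If $\kappa=2$, then $\omega_t$ converges smoothly away from the $(-2)$-curves to the orbifold K\"ahler--Einstein metric of $Y$. If $\kappa=1$, then $\omega_t$ converges smoothly to $f^*\omega_{\can}$ away from the singular and multiple fibers. In both cases the Gromov--Hausdorff limit is $Y$ with the distance induced by $\omega_{\can}$.
\end{cor}

For the Chern--Ricci flow, which does reduce to a scalar equation, Gromov--Hausdorff convergence on minimal surfaces of general type was proved in \cite{Sun26}. We do not discuss rates of convergence, and for fibers other than points and tori we leave open whether the convergence in (1) is locally uniform.

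Section \ref{back} collects the evolution equations and the results on Monge--Amp\`ere equations that we quote. Section \ref{unif} contains the uniform estimates. Parts (1) and (3) of Theorem \ref{main} are proved in Section \ref{conv}, and part (2) and Corollary \ref{surf} in Section \ref{GH}.

\section{Background and notation}\label{back}
From now on $X$ is as in Theorem \ref{main}, and $m:=n-\kappa$. By \cite{StT10}, the flow has a unique pluriclosed solution $\omega=\omega_t$ on a maximal interval $[0,t_{\max})$. The letters $c,C$ denote positive constants independent of $t$.

\subsection{Formulas}
Norms and traces refer to $\omega_t$ unless indicated otherwise, and repeated lower indices are summed in a unitary frame. We write $\nabla$ for the $(1,0)$-part of the Chern connection, and set
\[
\dv\xi:=g^{k\bar l}\p_{\bar l}\xi_k,\qquad \Delta u:=\dv\p u,\qquad\Box:=\p_t-\Delta,
\]
\[
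T_{ij\bar k}:=\p_ig_{j\bar k}-\p_jg_{i\bar k},\qquad Q_{i\bar j}:=T_{ik\bar l}\overline{T_{jk\bar l}}.
\]
For a Hermitian metric $H$ on a holomorphic bundle, $S^H$ denotes the $\omega$-trace of its Chern curvature. By \cite[Proposition 3.3]{StT10}, equation \eqref{PCF} can be written as $\dot g=-S^g+Q-g$. Taking the trace of both forms of the equation gives
\begin{equation}\label{divtau}
2\Re\dv\tau=|T|^2,\qquad \Box\log\det g=|T|^2-n.
\end{equation}
For time-dependent $H$ and a time-dependent section $s$, the Bochner formula is
\begin{equation}\label{Boch}
\Box|s|_H^2=(\dot H+S^H)(s,s)-|\nabla s|^2-|\bp s|^2+2\Re\langle\dot s-\nabla_p\p_{\bar p}s,s\rangle.
\end{equation}
The endomorphism $\dot H+S^H$ is $Q-1$ on the tangent bundle and $1-Q$ on the cotangent bundle, and it acts as a derivation on tensor products.

For a $(1,0)$-form $\xi$ we define
\begin{equation}\label{defL}
(\cL\xi)_i:=g^{k\bar l}\p_{\bar l}(\p_k\xi_i-\p_i\xi_k)+\p_i\dv\xi=\nabla_p\p_{\bar p}\xi_i+T_{pi\bar k}\p_{\bar p}\xi_k.
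\end{equation}

\begin{lem}\label{forms}
\begin{enumerate}
\item If $\dot\xi=\cL\xi-\lambda\xi$ with $\lambda\in\R$, then $\Box|\xi|^2\leq(1-2\lambda)|\xi|^2$. In particular, $\Box u=0$ implies $\Box|\p u|^2\leq|\p u|^2$.
\item Let $h$ be the pullback, by a holomorphic map, of a Hermitian metric with bounded Chern curvature. Then $\Box\log\tr h\leq C\tr h+1$ where $h\neq0$, with $C$ determined by the curvature bound.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), use \eqref{Boch} and $2\Re(T_{pi\bar k}\p_{\bar p}\xi_k\overline{\xi_i})\leq|\bp\xi|^2+Q(\xi,\xi)$, and note that $\cL\p u=\p\Delta u$. For (2), apply \eqref{Boch} to the differential $s$ of the map. We get $\Box|s|^2\leq|s|^2+C|s|^4-|\nabla s|^2$, and we conclude by $|\p|s|^2|\leq|s||\nabla s|$.
\end{proof}

We also need the identity
\begin{equation}\label{Bianchi}
\p_i\tau_j-\p_j\tau_i=\nabla_pT_{ij\bar p}.
\end{equation}
Indeed, since $\p_iT_{kj\bar l}-\p_jT_{ki\bar l}=\p_kT_{ij\bar l}$, the difference of the two sides is $T_{pi\bar k}T_{kj\bar p}+T_{pj\bar k}T_{ik\bar p}$. This vanishes, as one sees by exchanging $p$ and $k$ in the second term.

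\subsection{Potentials}
To a $(1,0)$-form $\xi$ we attach the real $1$-form $\sigma_\xi:=\sqrt{-1}(\bar\xi-\xi)$. The form $(d\sigma_\xi)^{1,1}$ has components $\p_{\bar j}\xi_i+\p_i\overline{\xi_j}$. If $B$ is a $(2,0)$-form, then each $B^k\wedge\bar B^k$ is a positive form. Hence, for a Hermitian metric $\omega$ and $\Omega=\omega+B+\bar B$, we have
\begin{equation}\label{pos}
\Omega^k|_W\geq\omega^k|_W,\qquad\gamma\wedge\Omega^{n-1}\geq\gamma\wedge\omega^{n-1}
\end{equation}
for all complex $k$-planes $W$ and all semipositive $(1,1)$-forms $\gamma$.

\begin{lem}
There are a K\"ahler form $\alpha$ and a $(1,0)$-form $a_0$ such that $\omega_0=\alpha+(d\sigma_{a_0})^{1,1}$.
\end{lem}
\begin{proof}
The $\p\bp$-lemma applied to $\p\omega_0$ gives such a decomposition with $\alpha$ closed. Let $\alpha'$ be a K\"ahler form. By \eqref{pos} and Stokes' theorem, $\int_Z(\alpha+s\alpha')^{\dim Z}>0$ for all $s\geq0$ and all irreducible subvarieties $Z$. The K\"ahler cone is a connected component of the set of classes with this property \cite{DP04}, and it contains $[\alpha+s\alpha']$ for large $s$. So $[\alpha]$ is a K\"ahler class. Adding a $\p$-exact form to $a_0$ makes $\alpha$ positive.
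\end{proof}

Let $\chi\geq0$ be the multiple of $f^*\omega_{\rm FS}$ lying in $2\pi c_1(K_X)$. Let $\mu$ be the smooth volume form with $\dd\log\mu=\chi$ and $\int_X\mu=1$. We set
\[
\theta_t:=e^{-t}\alpha+(1-e^{-t})\chi,\qquad F:=\log\frac{e^{mt}\omega^n}{\mu},\qquad V:=\binom n\kappa\int_X\chi^\kappa\wedge\alpha^m>0.
\]
Then $e^{mt}\int_X\theta_t^n=V+O(e^{-t})$. Also $\theta_t\geq c\chi$, and $\theta_t\geq c\theta_s$ whenever $|t-s|\leq1$. By \eqref{divtau},
\begin{equation}\label{evF}
\Box F=|T|^2+\tr\chi-\kappa.
\end{equation}
The next proposition is a version of the reduction and the estimates in \cite{Str16}.

\begin{prop}\label{red}
There are real functions $\phi_t$ with $\phi_0=0$ and $(1,0)$-forms $\eta_t$ such that
\begin{gather}
\omega=\theta_t+\dd\phi+(d\sigma_\eta)^{1,1},\label{dec}\\
(\Box+1)\phi=F-n+\tr\theta_t,\qquad\dot\phi+\phi=F-2\Re\dv\eta.\label{evphi}
\end{gather}
The tensor $\beta_{ij}:=\p_i\eta_j-\p_j\eta_i$ satisfies
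\begin{equation}\label{evbeta}
\p_{\bar k}\beta_{ij}=T_{ij\bar k},\qquad\dot\beta_{ij}+\beta_{ij}=\nabla_pT_{ij\bar p}.
\end{equation}
Moreover, $|\eta|^2\leq Ce^{-t}$, $|\beta|\leq C$ and $\Box(F+|\beta|^2)\leq\tr\chi$.
\end{prop}
\begin{proof}
Solve $\dot a+a=\tau+\frac12\p F$ with $a(0)=a_0$. By \eqref{PCF} we have $\omega=\theta_t+(d\sigma_a)^{1,1}$. Next solve the linear equation $(\Box+1)b=\frac12F-\dv a$ for a complex function $b$ with $b(0)=0$, and put $\eta:=a-\p b$, $\phi:=2\Re b$. This gives \eqref{dec} and \eqref{evphi}. The first identity in \eqref{evbeta} holds because $\theta_t$ is closed. Consequently
\[
\dot\eta+\eta=\tau+\p\dv\eta=\cL\eta.
\]
So $\Box|\eta|^2\leq-|\eta|^2$ by Lemma \ref{forms}, and the second identity in \eqref{evbeta} follows from \eqref{Bianchi}. Now \eqref{Boch} and \eqref{evbeta} give $\Box|\beta|^2\leq-|T|^2$. The maximum principle and \eqref{evF} yield the remaining claims.
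\end{proof}

The closed form
\[
\Omega:=\theta_t+\dd\phi+d\sigma_\eta
\]
has $(1,1)$-part $\omega$, and $|\Omega|\leq C$ by the bound on $\beta$. Using \eqref{pos} we get
\begin{equation}\label{mass}
\int_Xe^F\mu\leq V+Ce^{-t},\qquad\int_X\omega\wedge\alpha^{n-1}=\int_X\theta_t\wedge\alpha^{n-1}.
\end{equation}

\subsection{Degenerate complex Monge--Amp\`ere equations}
By Yau's theorem \cite{Yau78} there is $q\in C^\infty(X^\circ)$ such that $\alpha_{\rm SF}:=\alpha+\dd q$ restricts to a Ricci-flat K\"ahler metric on each fiber. If $\kappa=n$ we take $q=0$. We quote two results.

\begin{thm}[\cite{ST07,ST12,EGZ09}]\label{ST}
There is a bounded $\chi$-plurisubharmonic function $\psi$ on $X$ which on $X^\circ$ is the pullback of a smooth function on $Y^\circ$, and which satisfies
\[
\chi+\dd\psi=f^*\omega_{\can},\qquad\binom n\kappa(f^*\omega_{\can})^\kappa\wedge\alpha_{\rm SF}^m=e^\psi\mu\qquad\text{on }X^\circ.
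\]
\end{thm}

Since $\psi$ is bounded, the powers of $\chi+\dd\psi$ put no mass on $X\setminus X^\circ$. In particular, $\int_Xe^\psi\mu=V$.

\begin{thm}[\cite{EGZ08,DP10}; see also \cite{GPT23}]\label{Linf}
There is a constant $C$ with the following property. For every $t\geq0$ and every smooth $p\geq0$ with $\int_Xp^2\mu\leq1$, there is $u\in C^\infty(X)$ with
\[
|u|\leq C,\qquad\theta_t+\dd u>0,\qquad(\theta_t+\dd u)^n\geq C^{-1}e^{-mt}p\mu.
\]
\end{thm}

Here $u$ is Yau's solution with volume form proportional to $(1+p)\mu$ and $\sup u=0$. The cited papers provide the uniform bound.

Finally, we fix a function $\rho\leq0$ which is smooth on $X^\circ$, tends to $-\infty$ along $X\setminus X^\circ$, and satisfies $\dd\rho\geq-\chi/2$. We take $\rho=c\,f^*\log\sum|s_j|^2$, where the $s_j$ are sections of some $\mathcal O_{\PP^N}(k)$ cutting out $Y\setminus Y^\circ$, and $\rho=0$ if $Y^\circ=Y$. Note that $\rho\in L^{2n}(\mu)$.

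\section{Uniform estimates and long time existence}\label{unif}
\subsection{$C^0$-estimate}
We begin with a global barrier. As in \cite{ST16}, it is obtained by patching solutions of elliptic equations in time.

\begin{lem}\label{barrier}
There is a smooth function $w$ with $|w-\phi|\leq C$ and
\begin{equation}\label{evw}
(\Box+1)w\geq\tfrac12\tr\theta_t-C.
\end{equation}
Consequently $\phi\geq-C$ and, with $M_t:=\sup_X|\phi_t|$,
\begin{equation}\label{crude}
\log(\tr_\omega\alpha+\tr_\alpha\omega)\leq Ce^t(1+M_t).
\end{equation}
\end{lem}
\begin{proof}
Let $u_k$ be given by Theorem \ref{Linf} for $t=k\in\mathbb Z_{\geq0}$ and $p=1$. Take a partition of unity $\vartheta_k(t)$ subordinate to the intervals $(k-1,k+1)$ with $|\dot\vartheta_k|\leq C$. Put $u:=c_0\sum\vartheta_ku_k$ and $w:=\phi-u$. If $c_0>0$ is small, then
\[
\theta_t+\dd u\geq\tfrac12\theta_t+c_0\sum\vartheta_k(\theta_k+\dd u_k).
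\]
By \eqref{evphi} and the arithmetic-geometric mean inequality,
\[
(\Box+1)w\geq\tfrac12\tr\theta_t+F+ce^{-F/n}-C.
\]
This implies \eqref{evw}, and the minimum principle gives $w\geq-C$.

By \eqref{evw}, $\Box(e^tw)\geq\frac12\tr\alpha-Ce^t$. Both $\Phi=\log\tr\alpha$ and $\Phi=F+|\beta|^2$ satisfy $\Box\Phi\leq C\tr\alpha+C$. The maximum principle for $\Phi-Ae^tw$, with $A$ large, gives $\Phi\leq Ae^tw+Ce^t$. Since $\tr_\alpha\omega\leq Ce^F(\tr_\omega\alpha)^{n-1}$, we obtain \eqref{crude}.
\end{proof}

Next we bound averages of $\phi$ from above. The precise constant will be needed in Section \ref{conv}.

\begin{lem}\label{mono}
Let $p\geq0$ with $\int_Xp\mu=1$ be either constant or the pullback of a function in $C_c^\infty(Y^\circ)$. Then
\[
\int_X\phi_t\,p\mu\leq\int_Xp\log p\,\mu+\log V+C_p(1+t)e^{-t/2}.
\]
\end{lem}
\begin{proof}
Set $\tilde\tau:=\tau+\p F$. From $\p_k(g^{k\bar l}\det g)=-g^{k\bar l}\tau_k\det g$ we obtain
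\begin{equation}\label{ibp}
\int_X(\dv\xi)\mu=\int_X\langle\xi,\tilde\tau\rangle\mu
\end{equation}
for every $(1,0)$-form $\xi$. By \eqref{divtau} and \eqref{evF}, $\dot F=\Re\dv\tilde\tau+\frac12|T|^2+\tr\chi-\kappa$. Therefore
\[
\frac d{dt}\Big(\int_XF\mu+\kappa t\Big)=E(t):=\int_X\Big(|\tilde\tau|^2+\frac12|T|^2+\tr\chi\Big)\mu.
\]
Jensen's inequality and \eqref{mass} give $\int_XF\mu\leq C$, so $\int_0^tE\leq C(1+t)$.

Put $I(t):=\int_X\phi_tp\mu$. By \eqref{evphi}, and \eqref{ibp} with $\xi=p\eta$,
\[
\dot I+I=\int_XFp\mu-2\Re\int_X\langle\eta,p\tilde\tau-\p p\rangle\mu.
\]
Again by Jensen's inequality, the first term is at most $\int_Xp\log p\,\mu+\log V+Ce^{-t}$. Since $|\p p|^2\leq C_p\tr\chi$, the second term is at most $C_pe^{-t/2}E(t)^{1/2}$. We integrate this differential inequality, using $I(0)=0$ and the Cauchy--Schwarz bound
\[
e^{-t}\int_0^te^{s/2}E(s)^{1/2}ds\leq Ce^{-t/2}(1+t)^{1/2}.\qedhere
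\]
\end{proof}

The function $\phi$ need not be $\theta_t$-plurisubharmonic. The following lemma lets us pass from averages to pointwise bounds in spite of this.

\begin{lem}\label{disc}
Let $B_r\subset\C^n$ be the ball of radius $r\leq1$ about $0$, and $\omega_E$ the Euclidean metric. Suppose that $\theta$, $\phi$, $\eta$ are smooth on $\overline{B_r}$, that $\omega=\theta+\dd\phi+(d\sigma_\eta)^{1,1}$ is positive, and that
\[
\theta\leq A\omega_E,\qquad\omega\leq\Lambda\omega_E,\qquad|\eta|_\omega^2\leq\delta,
\]
where $A,\Lambda\geq1$ and $\delta>0$. Then
\[
\phi(0)\leq\frac1{|B_r|}\int_{B_r}\phi+C_n\Big(Ar^2+\sqrt\delta+\delta\log(1+\log\Lambda)\Big).
\]
\end{lem}
\begin{proof}
Fix a unit vector $v$ and restrict to the disc $D=\{zv:|z|<r\}$. The functions $b:=\eta(v)$ and $\gamma:=g(v,\bar v)$ satisfy
\[
|b|^2\leq\delta\gamma\leq\delta\Lambda,\qquad-\phi_{z\bar z}\leq A-\gamma+2\Re b_{\bar z}.
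\]
Write $s=|z|$, $\ell=\log(r/s)$, $x=(s/r)^{2n}$, and consider the kernel
\[
k(s):=\ell-\frac{1-x}{2n},\qquad k'(s)=-\frac{1-x}s.
\]
Since $k(r)=k'(r)=0$, Green's formula gives
\[
\phi(0)-\frac n{\pi r^{2n}}\int_Ds^{2n-2}\phi=-\frac2\pi\int_Dk\phi_{z\bar z}\leq CAr^2+\frac2\pi\int_D\big(|k'||b|-k\gamma\big),
\]
where we integrated $kb_{\bar z}$ by parts. We have $k=(x-1-\log x)/2n\geq(1-x)^2/4n$, and also $k\geq(1+\ell)/4$ when $\ell\geq1$. Thus
\[
|k'||b|-k\gamma\leq\frac{\delta(k')^2}{4k}\leq\frac{2n\delta}{s^2(1+\ell)}.
\]
So the region $s\geq r\Lambda^{-1/2}$ contributes at most $4\pi n\delta\log(1+\log\Lambda)$ to the last integral. In the remaining region we use $|k'||b|\leq\sqrt{\delta\Lambda}/s$, which contributes at most $2\pi\sqrt\delta$. Averaging over $v$ turns the weighted mean of $\phi$ over $D$ into its mean over $B_r$.
\end{proof}

\begin{thm}\label{C0}
We have $|\phi|\leq C$, $F\leq C$ and $\tr\chi\leq C$.
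\end{thm}
\begin{proof}
Fix a finite atlas. By Lemma \ref{disc}, the bound $|\eta|^2\leq Ce^{-t}$ and \eqref{crude}, we have
\begin{equation}\label{mean}
\phi_t(x)\leq\frac1{|B_r|}\int_{B_r(x)}\phi_t+Cr^2+Ce^{-t/2}\big(1+\log(1+M_t)\big)
\end{equation}
for all $x\in X$ and coordinate balls of radius $r\leq r_0$. Lemma \ref{mono} with $p=1$ and the bound $\phi\geq-C$ show that $\phi_t$ is bounded in $L^1$. Hence $M_t\leq C+C\log(1+M_t)$, and so $M_t\leq C$.

Choose $A\geq1$ with $A\theta_t\geq\chi$. The function $\Phi:=F+|\beta|^2-A\phi$ satisfies $\Box\Phi\leq-AF+C$ and $|\Phi-F|\leq C$, so the maximum principle gives $F\leq C$. Since $w$ is now bounded, \eqref{evw} becomes
\begin{equation}\label{evw2}
\Box w\geq\tfrac12\tr\theta_t-C.
\end{equation}
By Lemma \ref{forms}, $\Box(\log\tr\chi-Aw)\leq-\tr\chi+C$ for large $A$. This bounds $\tr\chi$.
\end{proof}

\subsection{Local regularity}
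We need a local form of the Calabi-type estimate of \cite{JS20,GJS23}. The metric $G$ in the proof comes from these papers and \cite{Str16}.

\begin{prop}\label{Calabi}
Let $g$ be a pluriclosed solution of \eqref{PCF} on $B_1\times[0,t_1]$ with $t_1\leq1$, and let $\beta$ satisfy \eqref{evbeta}. If $\Lambda^{-1}\omega_E\leq\omega\leq\Lambda\omega_E$ and $|\beta|\leq\Lambda$, then each derivative of $g$ is bounded on $B_{1/2}\times[t_1/2,t_1]$ in terms of its order, $n$, $\Lambda$ and $t_1$.
\end{prop}
\begin{proof}
Replace $(g,\beta,t)$ by $(e^tg,e^t\beta,e^t-1)$. This removes the zeroth order terms from the equations. On $T^{1,0}\oplus(T^{1,0})^*$ define
\[
|(Z,\xi)|_G^2:=|Z|^2+|\xi'|^2,\qquad\xi'_j:=\xi_j+Z^i\beta_{ij}.
\]
Let $s=(Z,\xi)$ be holomorphic and independent of time. By \eqref{evbeta}, $|\bp\xi'|^2=Q(Z,Z)$ and $\p_t\xi'_j-\nabla_p\p_{\bar p}\xi'_j=-T_{ij\bar p}\nabla_pZ^i$. Applying \eqref{Boch} to $Z$ and to $\xi'$, we get
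\[
\Box|s|_G^2=-|\nabla\xi'|^2-\sum_{i,p}\big|\nabla_pZ^i+\overline{T_{ij\bar p}}\,\xi'_j\big|^2.
\]
On the other hand, $\Box|s|_G^2=(\dot G+S^G)(s,s)-|\nabla^Gs|^2$. Maximizing both expressions over the first derivatives of $s$ at a point, we find $\dot G=-S^G$. In the coordinate frame this reads
\begin{equation}\label{HYM}
\dot G=g^{k\bar l}\big(\p_k\p_{\bar l}G-\p_kG\,G^{-1}\p_{\bar l}G\big).
\end{equation}

The connection form $\Upsilon:=\p G\,G^{-1}$ evolves by $\dot\Upsilon_i=\nabla_i\p_{\bar p}\Upsilon_p$. By the Bianchi identity, this equals $\nabla_p\p_{\bar p}\Upsilon_i+T_{pi\bar k}\p_{\bar p}\Upsilon_k$. So the proof of Lemma \ref{forms}(1) gives $\Box|\Upsilon|^2\leq0$. The matrix $G$ is uniformly equivalent to the identity. Hence the sum $G_0$ of its diagonal entries satisfies $\Box G_0\leq-c|\Upsilon|^2$ and $|\p G_0|\leq C|\Upsilon|$.

Let $\zeta$ be a cutoff function vanishing near the parabolic boundary. At a maximum point of $\zeta^2|\Upsilon|^2+AG_0$ with $\zeta>0$, we have $\zeta\p|\Upsilon|^2=-2|\Upsilon|^2\p\zeta-A\zeta^{-1}\p G_0$. It follows that
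\[
0\leq(C-cA)|\Upsilon|^2+CA\zeta^{-1}|\Upsilon|
\]
there. Taking $A$ large, we conclude that $\zeta|\Upsilon|\leq C$ everywhere. Thus, in the interior, each entry of $G$ solves a uniformly parabolic equation with bounded right hand side, and is H\"older continuous by the Krylov--Safonov estimate. Since $g^{-1}$ is a block of $G$, the $L^p$ and Schauder estimates for \eqref{HYM} give all higher derivatives.
\end{proof}

By \eqref{crude} and Theorem \ref{C0}, $\omega_t$ is uniformly equivalent to $\alpha$ on bounded time intervals. Proposition \ref{Calabi} then shows that $t_{\max}=\infty$, which is a special case of \cite{Str26}.

\section{Convergence of the flow}\label{conv}
In this section $o(1)$ denotes a quantity tending to zero as $t\to\infty$, uniformly on compact subsets of $X^\circ$. On $X^\circ$ we set
\[
v:=(1-e^{-t})\psi+e^{-t}q,\qquad\tilde\omega:=\theta_t+\dd v=(1-e^{-t})f^*\omega_{\can}+e^{-t}\alpha_{\rm SF}.
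\]
Then $\dot v+v=\psi$. On a given compact set, $\alpha_{\rm SF}+Cf^*\omega_{\can}>0$ for some $C$, so $\tilde\omega$ is positive there for large $t$. By Theorem \ref{ST},
\begin{equation}\label{ref}
\tilde\omega\geq(1-o(1))f^*\omega_{\can},\qquad\log\frac{\tilde\omega^n}{\omega^n}=\psi-F+o(1).
\end{equation}

\subsection{Convergence of the potentials}
\begin{prop}\label{pot}
We have $\phi_t=\psi+o(1)$.
\end{prop}
\begin{proof}
For the lower bound we adapt the barrier of \cite[Section 5.2]{Tak21}. Let $\e\in(0,\frac12)$, $C_0:=\sup|\phi|+\sup|\psi|+1$, and consider
\[
\Psi_\e:=\phi-(1-\e)v-\e\rho\qquad\text{on }K_\e:=\{\e\rho\geq-C_0\}.
\]
The set $K_\e$ is compact in $X^\circ$, and for large $t$ we have $\Psi_\e\geq0$ on $\p K_\e$ and $\theta_t+\dd\rho\geq0$. For a positive form $\gamma$ we have $\tr\gamma-n\geq\log(\gamma^n/\omega^n)$. Together with \eqref{evphi} and \eqref{ref}, this gives
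\begin{align*}
(\Box+1)\Psi_\e&=F-n+\tr\big((1-\e)\tilde\omega+\e(\theta_t+\dd\rho)\big)-(1-\e)\psi-\e\rho\\
&\geq n\log(1-\e)+\e\psi+o(1)\geq-C\e
\end{align*}
on $K_\e$ for $t\geq t_\e$, with $C$ independent of $\e$. By the minimum principle, $\Psi_\e\geq-C\e-C_\e e^{-t}$ on $K_\e$. Letting $t\to\infty$ and then $\e\to0$, we get $\phi\geq\psi-o(1)$.

Now approximate $e^\psi/V$, boundedly and almost everywhere, by functions $p$ as in Lemma \ref{mono}. Since $\phi$ is uniformly bounded, that lemma yields
\[
\limsup_{t\to\infty}\int_X(\phi_t-\psi)e^\psi\mu\leq0.
\]
Combined with the lower bound, this shows that $\phi_t\to\psi$ in $L^1(X)$. Finally, let $t\to\infty$ and then $r\to0$ in \eqref{mean}. As $\psi$ is continuous on $X^\circ$, we obtain $\phi\leq\psi+o(1)$.
\end{proof}

\subsection{Estimate for the eigenvalues}
We turn the smallness of the potential into a sharp bound for the metric, in the spirit of \cite{TWY18}.

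\begin{prop}\label{lower}
We have $\omega_t\geq(1-o(1))f^*\omega_{\can}$.
\end{prop}
\begin{proof}
Let $\lambda_i$ be the eigenvalues of $\tilde\omega$ with respect to $\omega$, and $\cE:=\sum_i(\lambda_i-1-\log\lambda_i)$. By \eqref{evphi}, \eqref{ref} and Proposition \ref{pot}, the function $U:=\phi-v$ satisfies
\[
U=o(1),\qquad\Box U=\cE+o(1).
\]
Fix $\e\in(0,1)$. From $\log\lambda\leq\e-1+\lambda/(1+\e)$ we get $\lambda_i\leq(1+\e)(1+\cE/\e)$.

Let $B=\{|y|\leq1\}$ be a coordinate ball in $Y^\circ$, and $\ell$ a linear function of $y$ of norm one. On $f^{-1}(B)$ put
\[
W:=|\p(\ell\circ f)|_\omega^2-|\p\ell|^2_{\omega_{\can}}\circ f.
\]
Since $\tr\chi\leq C$, the pullback of a smooth function on $B$ has bounded gradient and Laplacian. Since $\Box(\ell\circ f)=0$, Lemma \ref{forms} gives $\Box W\leq C$. By \eqref{ref} and the bound on $\lambda_i$, there is $C_1$ independent of $\e$ such that for large $t$
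\[
W\leq C_1,\qquad W\leq C_1\e+C_1\cE/\e.
\]
On $f^{-1}(B)\times[t_0,t_0+\e]$, consider
\[
\Phi:=(t-t_0)W-C_1\e^{-1}U-C_1\e|y|^2.
\]
As $t_0\to\infty$, we have $\Box\Phi\leq C\e+o(1)$, and $\Phi\leq o(1)$ on the parabolic boundary. So $\Phi\leq C\e^2+o(1)$. Evaluating at $y=0$ and $t=t_0+\e$ gives $W\leq C\e+o(1)$ on the central fiber. These bounds are uniform in $\ell$, and uniform as the center of $B$ ranges over a compact set. Since $\e$ is arbitrary, the operator norm of $df$ with respect to $\omega_t$ and $\omega_{\can}$ is at most $1+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We measure the size of a $(1,1)$-form on a set $K$ by $\|\gamma\|_K:=\int_K|\gamma|_\alpha\alpha^n$, where $|\gamma|_\alpha$ is the sum of the absolute values of the eigenvalues. By \eqref{mass} and the remark after Theorem \ref{ST}, $\|\omega_t\|_X\to\|f^*\omega_{\can}\|_{X^\circ}$. Let $K\subset X^\circ$ be compact and $\delta>0$. For large $t$ the form $\omega_t-(1-\delta)f^*\omega_{\can}$ is semipositive on $K$, so
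\[
\|\omega_t-f^*\omega_{\can}\|_K+\|\omega_t\|_{X\setminus K}\leq\|\omega_t\|_X-(1-2\delta)\|f^*\omega_{\can}\|_K.
\]
We let $t\to\infty$, then $\delta\to0$, and then let $K$ exhaust $X^\circ$.
\end{proof}

\subsection{Higher order estimates}
We stretch the fibers, following \cite{GTZ13,FZ15,ToZ15}.

\begin{proof}[Proof of Theorem \ref{main}(3)]
Over a small ball $B\Subset Y^\circ$ the fibration has a section. So $f^{-1}(B)$ is the quotient of $B\times\C^m$ by a family of lattices with holomorphic generators $e_1(y),\dots,e_{2m}(y)$. The case $\kappa=n$ is included as $m=0$. Define real fiber coordinates $x_a$ by $z=\sum x_ae_a(y)$. The components of
\[
\varpi:=dz-\sum x_a\,de_a=\sum e_a\,dx_a
\]
are lattice-invariant $(1,0)$-forms, and
\[
h_t:=\sqrt{-1}\sum dy^j\wedge d\bar y^j+e^{-t}\sqrt{-1}\sum\varpi^k\wedge\bar\varpi^k
\]
is a Hermitian metric on $f^{-1}(B)$, uniformly equivalent to $\theta_t$. The map $D_t(y,z):=(y,e^{t/2}z)$ satisfies $D_t^*h_t=h_0$ on $B\times\C^m$. So, after shrinking $B$, the curvature of $h_t$ is bounded independently of $t$.

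Since $\p_th_t\leq0$, Lemma \ref{forms} gives $\Box\log\tr h_t\leq C\tr h_t+1$. Let $\zeta$ be the pullback of a cutoff function on $B$. Then $|\Delta\log\zeta|\leq C\zeta^{-2}$, because $\tr\chi\leq C$. By \eqref{evw2}, for large $A$,
\[
\Box\big(\log(\zeta^2\tr h_t)-Aw\big)\leq-\tr h_t+C\zeta^{-2}.
\]
The maximum principle gives $\zeta^2\tr h_t\leq C$. Moreover, $F\leq C$ means that $\omega^n\leq Ch_t^n$. So $\omega_t$ is uniformly equivalent to $h_t$ over a smaller ball.

Apply Proposition \ref{Calabi} to $D_{t_0}^*\omega_t$ and $D_{t_0}^*\beta_t$ for $t\in[t_0-1,t_0]$. We find that $D_t^*\omega_t$ has locally uniform $C^\infty$ bounds, which gives the curvature bound. In the coordinates $(y,x)$, the coefficients of $D_t^*\omega_t$ are periodic in each $x_a$ with period $e^{-t/2}$. For a real function $b$ with this period, each $\p_{x_a}^kb$ with $k\geq1$ has a zero in every period. Hence $|\p_{x_a}b|\leq e^{-kt/2}\sup|\p_{x_a}^{k+1}b|$ for all $k$. Thus every derivative of the coefficients which involves some $x_a$ decays faster than any power of $e^{-t}$.

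Undoing the stretching, we obtain locally uniform $C^\infty$ bounds for $\omega_t$, and part (1) gives smooth convergence. We also see that, on a fiber, the difference between $e^t\omega_t$ and its average over translations tends to zero smoothly. By \eqref{dec}, this average is the average of $\alpha$, which is a flat metric independent of $t$.
\end{proof}

\section{Gromov--Hausdorff convergence}\label{GH}
Let $d_t$ and $d_{\can}$ be the distances of $(X,\omega_t)$ and $(Y^\circ,\omega_{\can})$, and let $B_t(x,r)$ denote balls for $d_t$. By Theorem \ref{C0}, the maps $f\colon(X,d_t)\to\PP^N$ are uniformly Lipschitz.

\subsection{Volume of balls}
For K\"ahler metrics, estimates of the following type are due to Guo--Phong--Song--Sturm \cite{GPSS24}. Like them we use an auxiliary Monge--Amp\`ere equation. The closed form $\Omega$ makes integration by parts possible in our setting.

\begin{lem}\label{vol}
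For all $x\in X$, $t\geq0$ and $r\leq1$, we have $\mu(B_t(x,r))\geq cr^{4n}$.
\end{lem}
\begin{proof}
Put $\nu(r):=\int_{B_t(x,r)}e^F\mu$. Take a smooth function $p$ supported in $B_t(x,r)$ with $0\leq p\leq c_0\nu(r)^{-1/2}e^F$, and with equality on the right in $B_t(x,r/2)$. Since $F\leq C$, we have $\int_Xp^2\mu\leq1$ for a uniform $c_0>0$. Let $u$ be given by Theorem \ref{Linf}. Then $\gamma:=\theta_t+\dd u$ is positive, and $\tr\gamma\geq c\nu(r)^{-1/2n}$ on $B_t(x,r/2)$.

The function $b:=u-\phi$ is uniformly bounded, and $\gamma-\Omega=d(d^cb-\sigma_\eta)$, where $d^c:=\frac{\sqrt{-1}}2(\bp-\p)$. Let $0\leq\zeta\leq1$ be a Lipschitz function equal to $1$ on $B_t(x,r/2)$ and to $0$ outside $B_t(x,r)$, with $|d\zeta|\leq2/r$. By Stokes' theorem, \eqref{pos} and the bounds on $\Omega$ and $\eta$,
\begin{align*}
\int_X\zeta^2e^b(\gamma-\Omega)\wedge\Omega^{n-1}&=-\int_Xe^b(\zeta^2db+2\zeta d\zeta)\wedge(d^cb-\sigma_\eta)\wedge\Omega^{n-1}\\
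&\leq\int_Xe^b\big(-c\zeta^2|db|^2+C\zeta^2|db|+C\zeta|d\zeta|(|db|+1)\big)\omega^n\\
&\leq Cr^{-2}\int_{B_t(x,r)}\omega^n.
\end{align*}
Using \eqref{pos} once more, we obtain $\nu(r/2)\leq Cr^{-2}\nu(r)^{1+1/2n}$. So $J(r):=r^{-4n}\nu(r)$ satisfies $J(r/2)\leq C_1J(r)^{1+1/2n}$. If $J(r)\leq C_1^{-2n}$, then $J(2^{-k}r)\leq J(r)$ for all $k$. This is impossible, because $\omega_t$ is smooth and hence $J(s)\to\infty$ as $s\to0$. Thus $\nu(r)\geq cr^{4n}$, and $F\leq C$ gives the claim.
\end{proof}

\subsection{Convergence of the distances}
Throughout this subsection, let $t_j\to\infty$, and let $x_j,x_j'\in X$ satisfy $f(x_j)\to y\in Y^\circ$ and $f(x'_j)\to y'\in Y^\circ$.

\begin{lem}\label{dup}
We have $\limsup_jd_{t_j}(x_j,x'_j)\leq d_{\can}(y,y')$.
\end{lem}
\begin{proof}
Fix a small $r>0$. We claim that the set of $(x,x')\in X^\circ\times X^\circ$ with
\begin{equation}\label{bad}
d_t(x,x')>d_{\can}(f(x),f(x'))+r
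\end{equation}
has measure tending to zero. It suffices to show this near a given pair. Since $X^\circ\to Y^\circ$ is a fiber bundle with connected fibers, the pair is joined by a smooth path $\gamma\colon[0,1]\to X^\circ$ whose projection has length within $r/4$ of the distance. Using the exponential map of $\alpha$, deform it to
\[
s\mapsto\exp_{\gamma(s)}\big((1-s)Z(s)+sZ'(s)\big),
\]
where $Z,Z'$ are small parallel fields along $\gamma$. These paths are parametrized by their endpoints $(x,x')$ in a neighborhood of the given pair, and their projections have length within $r/2$ of the distance. For each $s$, evaluation at $s$ pushes $\mu\times\mu$ forward to a measure bounded by $C\mu$. So the integral over $(x,x')$ of the absolute difference between the $\omega_t$-length and the $f^*\omega_{\can}$-length is at most $C\int_X|\omega_t-f^*\omega_{\can}|_\alpha^{1/2}\mu$. This tends to zero by Theorem \ref{main}(1), proving the claim.

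By Lemma \ref{vol}, for large $j$ the set $B_{t_j}(x_j,r)\times B_{t_j}(x'_j,r)$ contains a pair in $X^\circ\times X^\circ$ for which \eqref{bad} fails. Its image lies within $Cr$ of $(y,y')$ in $\PP^N\times\PP^N$. Since $d_{\can}$ is continuous on $Y^\circ\times Y^\circ$, the lemma follows by letting $r\to0$.
\end{proof}

For the opposite inequality we must rule out shortcuts near $X\setminus X^\circ$. For $s\leq t$, let $P_{s,t}$ send data at time $s$ to the solution of $\Box u=0$ at time $t$. At each point it is given by a probability measure. By Duhamel's formula and Lemma \ref{forms},
\begin{equation}\label{heat}
\frac d{ds}P_{s,t}b_s=P_{s,t}(\Box b)_s,\qquad|dP_{s,t}u|^2_{\omega_t}\leq e^{t-s}P_{s,t}|du|^2_{\omega_s}.
\end{equation}

\begin{lem}\label{cut}
There are functions $\zeta_R\in C_c^\infty(X^\circ)$, $R\geq1$, with $0\leq\zeta_R\leq1$ and $\zeta_R=1$ on $\{\rho\geq-2R\}$, such that
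\[
\int_{t-1}^t\vartheta(s)P_{s,t}|d\zeta_R|^2_{\omega_s}\,ds\leq\frac CR\|\vartheta\|_{C^1}\qquad\text{on }X
\]
for all $t\geq1$ and all $0\leq\vartheta\in C_c^\infty(t-1,t)$.
\end{lem}
\begin{proof}
Let $H$ be a smooth convex function with $H(x)=x$ for $x\geq-1$, $H$ constant for $x\leq-4$, and $H''>0$ on $[-3,-2]$. Let $k\colon\R\to[0,1]$ be smooth, with $k=0$ on $(-\infty,-3]$ and $k=1$ on $[-2,\infty)$. Put $\rho_R:=RH(\rho/R)$ and $\zeta_R:=k(\rho/R)$. Then $\rho_R$ is smooth on $X$ and $\rho\leq\rho_R\leq0$. Since $\Delta\rho_R\geq-\tr\chi+R^{-1}H''(\rho/R)|\p\rho|^2$, we have
\begin{equation}\label{dzeta}
|d\zeta_R|^2\leq CR^{-1}(\Delta\rho_R+C).
\end{equation}

As $\rho\in L^{2n}(\mu)$, we may apply Theorem \ref{Linf} at time $t$ with $p=c(-\rho_R)^n$, where $c$ is independent of $R$. Since $F\leq C$, the resulting function $u$ satisfies $\Delta u\geq c|\rho_R|-C\tr\theta_s$ at all times $s\in[t-1,t]$. By \eqref{evw2}, $\Box(Aw-u)\geq c|\rho_R|-C$ for large $A$. The function $Aw-u$ is bounded, so \eqref{heat} gives
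\[
\int_{t-1}^tP_{s,t}|\rho_R|\,ds\leq C.
\]
Using \eqref{heat} again and integrating by parts in $s$, we find
\[
\int_{t-1}^t\vartheta P_{s,t}\Delta\rho_R\,ds=\int_{t-1}^t\vartheta'P_{s,t}\rho_R\,ds\leq C\|\vartheta\|_{C^1}.
\]
The lemma now follows from \eqref{dzeta}.
\end{proof}

The use of the heat flow in the next proof, to pass from an integral gradient bound to a Lipschitz bound, is familiar from Bakry--\'Emery theory (cf.\ \cite{AGS15}).

\begin{lem}\label{dlow}
We have $\liminf_jd_{t_j}(x_j,x'_j)\geq d_{\can}(y,y')$.
\end{lem}
\begin{proof}
Fix $\e,\delta\in(0,1)$. By smoothing a truncated distance function, we find a bounded $u\in C^\infty(Y^\circ)$ with $|du|_{\omega_{\can}}\leq1+\e$ and $u(y')-u(y)\geq d_{\can}(y,y')-\e$. Below, $C$ may depend on $u,y,y'$, but not on $\delta,R,j$. Choose $0\leq\vartheta_j\in C_c^\infty(t_j-\delta,t_j)$ with $\int\vartheta_j=1$ and $\|\vartheta_j\|_{C^1}\leq C\delta^{-2}$, and set
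\[
u_R:=\zeta_R\cdot(u\circ f),\qquad U_j:=\int\vartheta_j(s)P_{s,t_j}u_R\,ds.
\]
For fixed $R$ and large $s$, Proposition \ref{lower} gives $|du_R|_{\omega_s}\leq1+2\e+C|d\zeta_R|_{\omega_s}$. By \eqref{heat}, the inequalities of Jensen and Minkowski, and Lemma \ref{cut}, we obtain for large $j$
\[
|dU_j|_{\omega_{t_j}}\leq e^{\delta/2}\big(1+2\e+C\delta^{-1}R^{-1/2}\big)\qquad\text{on all of }X.
\]

Let $b$ be the pullback to $X$ of a smooth function on $\PP^N$ comparable to the squared distance from $y$. For large $R$ we have $|u_R-u(y)|\leq C\sqrt b$ on $X$. Since $|\Delta b|\leq C\tr\chi\leq C$, we have $P_{s,t_j}b\leq b+C\delta$ for $s\geq t_j-\delta$. As $b(x_j)\to0$, it follows that $|U_j(x_j)-u(y)|\leq C\sqrt\delta$ for large $j$. The same holds for $x_j'$ and $y'$. Therefore
\[
d_{\can}(y,y')-\e-C\sqrt\delta\leq e^{\delta/2}\big(1+2\e+C\delta^{-1}R^{-1/2}\big)\liminf_jd_{t_j}(x_j,x'_j).
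\]
We let $R\to\infty$, $\delta\to0$ and $\e\to0$, in this order.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{main}(2)]
By Lemmas \ref{dup} and \ref{dlow}, $d_t(x,x')\to d_{\can}(f(x),f(x'))$ uniformly on compact subsets of $X^\circ\times X^\circ$. Given $\e\in(0,1)$, choose a compact set $K\subset Y^\circ$ with $\mu(X\setminus f^{-1}(K))<c\e^{4n}$, where $c$ is the constant of Lemma \ref{vol}. Then $f^{-1}(K)$ is $\e$-dense in $(X,d_t)$ for every $t$. Passing to the limit, we see that every point of $Y^\circ$ is within distance $\e$ of $K$. In particular, the completion of $(Y^\circ,d_{\can})$ is compact. The surjection $f\colon f^{-1}(K)\to K$ has distortion tending to zero. Hence the Gromov--Hausdorff distance from $(X,d_t)$ to the completion is at most $3\e$ for large $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surf}]
By the classification of surfaces, $K_X$ is semiample. If $\kappa=2$, then $X\setminus X^\circ$ is the union of the $(-2)$-curves, and $\omega_{\can}$ is the orbifold K\"ahler--Einstein metric of \cite{Kob85}, by the uniqueness in \cite{EGZ09}. If $\kappa=1$, then $X\setminus X^\circ$ is the union of the singular and multiple fibers, and the other fibers are elliptic curves. So all parts of Theorem \ref{main} apply. The completion of $(Y^\circ,\omega_{\can})$ is homeomorphic to $Y$ by \cite{LTZ26}.
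\end{proof}

\end{document}
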